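\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\M{\mathbb M}
\def\S{\mathcal S}
\def\C{\mathcal C}
\def\L{\mathcal L}
\def\J{\mathcal J}
\def\p{\partial}
\def\e{\epsilon}
\def\sech{\operatorname{sech}}
\def\spt{\operatorname{spt}}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\begin{document}

\begin{center}\Large\textbf{Flat singular points of stationary varifolds\\ that are not branch points}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\textbf{Abstract.}}

We prove that, in Euclidean space of any dimension at least 4, a stationary integral varifold of codimension one can have a double hyperplane as its unique tangent at a point without being a multi-valued graph over it in any neighbourhood of that point. In $\R^4$ the examples are immersed minimal hypersurfaces with an isolated singularity whose link has any prescribed genus.

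\setcounter{section}{-1}
\section{Introduction}

Stationary varifolds are the critical points of area in the widest sense used in geometric measure theory, and they include the solutions of most versions of Plateau's problem. A singular point of such an object is usually studied in two steps. One first determines the tangent varifolds at the point, and one then tries to read the local structure from the tangent behaviour.

In dimension one both steps are well understood. Allard and Almgren \cite{AA} proved that tangents are unique under a lower density bound, and that integral varifolds are locally finite unions of geodesic segments. Liang \cite{Li} removed the density bound from the uniqueness statement, while an example of Kol\'a\v r \cite{Ko} shows that without this bound uniqueness fails in dimension two. In every dimension, Allard's theorem \cite{Al} carries out both steps for an integral varifold when a tangent is a plane of multiplicity one: near the point, the varifold is a smooth graph over this plane.

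This article concerns the next case, a hyperplane of multiplicity two. The standard models are two tangent sheets and branch points (see \cite{SW}), and they are two-valued graphs. A small catenoid is close to a double plane and is not a graph, but it has no point of density two. The question is therefore whether necks can be present at all scales around a point where the double plane is actually a tangent.

Graphical structure is known under additional assumptions. Minter and Wickramasekera \cite{MW} prove it for a class of stable hypersurfaces, and Becker-Kahn, Minter and Wickramasekera \cite{BMW} under a topological separation condition. It is also the hypothesis behind the stratification of the branch set in \cite{KMW}. The recent bound \cite{OA} on the dimension of the singular set needs no such assumption, but does not describe individual points. In the negative direction, De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS} construct, in each dimension $\ge3$, a smooth Riemannian metric and an immersed minimal hypersurface with infinite topology near a point where the tangent is a double plane. They ask whether there are similar examples in Euclidean space.

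We show that graphical structure fails in Euclidean space, even when the tangent is approached at an arbitrarily high polynomial rate. Write points of $\R^4$ as $(X,w)\in\R^3\times\R$, and let $P=\R^3\times\{0\}$.

\begin{thm}\label{main}
Let $N\ge1$ be an integer, let $m\ge2$ be even, and let $S$ be the closed orientable surface of genus $N-1$. There are $R>0$ and a proper smooth minimal immersion of $S\times(0,1)$ into $B(0,R)\setminus\{0\}\subset\R^4$ whose varifold $V$ has the following properties.

$1^\circ$ $V$ is a stationary integral $3$-varifold in $B(0,R)$. Its only tangent varifold at $0$ is $2V_P$, and $|w|\le|X|^{m-1/2}$ on $\spt V$.

$2^\circ$ There are $N$ open half lines in $P$, issued from $0$, which do not meet the orthogonal projection of $\spt V$ onto $P$. In particular, $V$ is not a multi-valued graph over any neighbourhood of $0$ in $P$.

$3^\circ$ There are $p>1$ and a function $\rho(z)\sim z^m|\log z|^{-p}$ with this property. If $y$ tends to $0$ along one of the half lines, the dilation of $V$ by $\rho(|y|)^{-1}$ about $y$ converges smoothly, with multiplicity one, to the product of a catenoid with a line.
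\end{thm}

Thus tangent planes perpendicular to $P$ occur arbitrarily near the origin, and the topology of the link is not bounded in terms of the density. To our knowledge these are the first such examples among Euclidean hypersurfaces. They show that the separation condition of \cite{BMW} cannot be dropped, even at a point with a unique flat tangent. Our examples have finite topology and we do not claim that they are embedded, so the parts of the question in \cite{DHLS} concerning infinite topology and embeddedness are not settled here.

As for the proof, we join two sheets $w=\pm U(X)$ along $N$ half lines by tubes whose cross sections are catenoids of radius $\rho$. The function $U$ is harmonic, with line sources of strength $2\pi\rho$, and the tubes fit the sheets when $\rho$ solves a nonlocal equation. We solve this equation in Section 2. Its resonance with a harmonic polynomial of degree $m$ produces the logarithm in $3^\circ$. In Section 3 we build the hypersurface and improve it until its mean curvature vanishes to any prescribed order at $0$.

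The remaining difficulty is that the catenoid is unstable. Along each tube the Jacobi equation contains a wave of frequency about $1/\rho$, so the Jacobi operator has no scale invariant inverse. In Section 4 we separate this wave and obtain an estimate that loses only a fixed power of $|X|$. This suffices to find an exact solution in Section 5. The last section treats higher dimensions.

Several ideas come from earlier work. Matching catenoids to logarithmic singularities is the basis of Kapouleas' doubling constructions \cite{Ka}, and line sources are used similarly in slender body theory \cite{KR}. High order approximations were combined with inverses having polynomial loss in \cite{MM,MMP}, to deal with resonances. Singular minimal hypersurfaces with slowly varying stable cross sections were constructed by Simon \cite{Si23} and Sz\'ekelyhidi \cite{Sz}. Apart from standard facts about varifolds \cite{Si} and interior elliptic estimates \cite{GT}, the proof is self-contained.

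\section{Definitions and preliminaries}

\subsection{Basic notations}

We fix $N$ and $m$, and set $a=m-1$. We write $X=(x,z)\in\R^2\times\R$, $s=|x|$, $r=|X|$, and $t=-\log z$ when $z>0$. The notation $f\lesssim g$ means $f\le Cg$. We fix a smooth $\zeta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $\Gamma$ be the group generated by the rotation of angle $2\pi/N$ in the $(x_1,z)$-plane and by the reflections $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$. The orbit of $(0,0,1)$ consists of $N$ unit vectors $e_1,\dots,e_N$. \emph{The half lines} are the sets $(0,\infty)e_i$.

Let $\C=\{z>0,\ s\le z/(10N)\}$. Its $N$ images under $\Gamma$ are disjoint. All functions on $\R^3$ will be $\Gamma$-invariant, and formulas written in $\C$ are extended by $\Gamma$. Let $\chi=\zeta(20Ns/z)$ in $\C$, and $\chi=0$ outside $\Gamma\C$. Let $d$ be a $\Gamma$-invariant $1$-homogeneous function which is smooth and positive off the half lines and equals $s$ in $\C$. Set
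\[\omega=d/r,\qquad \lambda=r^m/d,\qquad\text{so that }\ \omega\lambda=r^a .\]

\begin{defn}\label{class}
On $\{d\ge r^{m+1}\}$, the admissible vector fields are $z\p_z$, $s\p_{x_1}$, $s\p_{x_2}$ in $\C$, and $r\p_{X_i}$ where $\omega$ is bounded below. A smooth function, defined for small $r$, belongs to $\S^b$ if it and all its iterated admissible derivatives are $O(r^{b'})$ for every $b'<b$. We use the same notation on subsets, and for functions of $z$ alone.
\end{defn}

Thus $\S^b\S^{b'}\subset\S^{b+b'}$, and $\omega,\log r,\log d\in\S^0$. A smooth function of bounded elements of $\S^0$ is in $\S^0$.

\subsection{Varifolds and normal graphs}

We follow \cite{Si}. A properly immersed hypersurface $M$ induces an integral varifold $V_M$, which is stationary if $M$ is minimal. The tangent varifolds of $V$ at $0$ are the weak limits of its dilations by factors tending to infinity.

Let $M$ be two-sided, with second fundamental form $A$ and scalar mean curvature $H$. Let $H(\phi)$ be the mean curvature of the normal graph of $\phi$. With the appropriate sign convention, $H(\phi)$ has linearization $\J=\Delta_M+|A|^2$ at $\phi=0$. For any length $\delta>0$, $\delta H(\phi)$ is a universal smooth function of
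\begin{equation}\label{jets}
(\phi/\delta,\ \nabla\phi,\ \delta\nabla^2\phi)\quad\text{and}\quad(\delta A,\ \delta^2\nabla A),
\end{equation}
as long as $|\phi||A|<1/2$.

\subsection{The catenoid}

The catenoid $(\cosh\xi\,e^{i\theta},\xi)$ has metric $\cosh^2\xi\,(d\xi^2+d\theta^2)$ and Jacobi operator $\sech^2\xi\cdot L$, where
\[L=\p_\xi^2+\p_\theta^2+2\sech^2\xi .\]
A function of $(\xi,\theta)$ is \emph{symmetric} if it is even in $\xi$ and involves only the modes $\cos2k\theta$. The function $j(\xi)=\xi\tanh\xi-1$ is symmetric and $Lj=0$. Put
\[Q(u,v)=\int(u_\xi v_\xi+u_\theta v_\theta-2\sech^2\xi\,uv)\,d\xi\,d\theta .\]

\begin{lem}\label{cat}
$1^\circ$ There are $\mu>0$ and a positive even function $e(\xi)$ with $Le=\mu\cosh^2\xi\,e$. This function and its derivatives decay faster than any power of $\sech\xi$.

$2^\circ$ If $\tilde e$ is close enough to $e$ in $L^2(\cosh^6\xi\,d\xi)$, then
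\[Q(v,v)\gtrsim\int(v_\xi^2+v_\theta^2+\sech^2\xi\,v^2)\,d\xi\,d\theta\]
for all compactly supported symmetric $v$ with $\int v\tilde e\cosh^2\xi\,d\xi\,d\theta=0$.

$3^\circ$ $L$ has a linear right inverse on compactly supported symmetric functions. If $g$ is supported in $\{|\xi|\le\Xi\}$, then $\|L^{-1}g\|_{C^k(|\xi|\le\Xi)}\le C_k(1+\Xi)^2\|g\|_{C^k}$.
\end{lem}

\begin{proof}
The conformal map $(\xi,\theta)\mapsto(\sech\xi\,e^{i\theta},\tanh\xi)$ turns $Q(v,v)$ into $\int_{S^2}|\nabla v|^2-2v^2$. No spherical harmonic of degree one is symmetric. Hence, on the symmetric part of $H^1(S^2)$, the form $Q$ is nondegenerate and has index one.

In particular $Q$ takes negative values. Since $|A|\to0$ at infinity on the catenoid, minus its Jacobi operator has a negative lowest eigenvalue $-\mu$. Its positive eigenfunction $e$ is even and radial. The equation $e''=(\mu\cosh^2\xi-2\sech^2\xi)e$ gives the decay in $1^\circ$.

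We have $Q(v,e)=-\mu\int ve\cosh^2\xi$ and $Q(e,e)<0$. So $Q$ is coercive on $\{v:\int ve\cosh^2\xi=0\}$. This persists when the constraint is slightly changed in $L^2(S^2)$, which is $2^\circ$.

For $3^\circ$, solve the radial mode with zero Cauchy data at $\xi=0$, using the solutions $\tanh\xi$ and $j$ of the homogeneous equation. On the other modes $-\p_\theta^2\ge4$, so $-L$ is coercive and has a bounded inverse $H^k\to H^{k+2}$ on the cylinder.
\end{proof}

\section{Harmonic functions with sources on half lines}

Far from its waist, a catenoid of radius $\rho$ has height close to $\rho\log(2s/\rho)$. We look for a function $\rho(z)$ and a harmonic function having this behaviour near the half lines.

For an integer $J\ge0$, let $G_J(X,Y)$ be $|X-Y|^{-1}$ minus its Taylor polynomial of degree $J$ in $X$ at $0$. For $F$ and $\sigma$ supported in $\{r\le e^{-1}\}$ and $\{z\le e^{-1}\}$, set
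\begin{equation}\label{pot}
W(X)=-\frac1{4\pi}\int G_J(X,Y)F(Y)\,dY-\frac12\sum_{i=1}^N\int_0^\infty G_J(X,z'e_i)\sigma(z')\,dz' .
\end{equation}
When $F=0$ we denote this function by $U_J[\sigma]$.

\begin{lem}\label{reg}
Let $\sigma\in\S^b$. Let $F$ be smooth, vanish on $\{d<2r^{m+1}\}$, and satisfy $d^2F\in\omega\S^b$. Assume either that $J<b\le J+1$, or that $F=0$, $J=b=m$ and $\sigma=O(z^mt^{-p})$ with $p>1$. Then $W\in\S^b$ and $\Delta W=F$ off the half lines. Moreover there is a function $W^\flat(z)\in\S^b$ such that
\[W-\sigma\log s-W^\flat\in\omega\S^b\quad\text{in }\C .\]
\end{lem}

\begin{proof}
We have $|G_J|\lesssim|X|^J|Y|^{-J-1}$ for $|Y|\le|X|/2$, and $|G_J|\lesssim|X|^{J+1}|Y|^{-J-2}$ for $|Y|\ge2|X|$. The source has total variation $O(R^{b'+1})$ in $\{R\le r\le2R\}$, for each $b'<b$. Summing over dyadic annuli, we find that the mean of $|W|$ on such an annulus is $O(R^{b'})$. In the second case of the statement, the sum over the small annuli converges because $p>1$. Away from the half lines, interior estimates now give the result.

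In a cone slightly larger than $\C$, the function $\tilde W=W-\sigma\log s$ satisfies
\[\Delta\tilde W=F-\sigma''\log s\]
across the half line. Rescale the annulus to unit size. Since $|F|\lesssim r^{b'-1}/s$, the right side and each of its $z$-derivatives are $O(R^{b'})$ in $L^q$, for every $q<2$. By induction, all the $\p_z^i\tilde W$ are $O(R^{b'})$ in $W^{2,q}$. Hence they are $O(R^{b'})$ in $C^{2-2/q}$ on each slice $z=\text{const}$.

Set $W^\flat(z)=\tilde W(0,z)$. Then $(z\p_z)^i(\tilde W-W^\flat)=O(\omega^{2-2/q}r^{b'})$. As $\omega\ge r^m$ and $q$ is arbitrarily near $2$, this is the required bound. The bounds on the $x$-derivatives follow by induction from interior estimates, on discs of radius $s/2$, for
$\Delta_x(\tilde W-W^\flat)=F-\sigma''\log s-\p_z^2\tilde W$.
\end{proof}

The operator $\sigma\mapsto U_J[\sigma]^\flat$ is unbounded. We avoid this by evaluating slightly off the half line. Let $0<\e<1/2$, to be fixed below, and put $X_z=(z^{1+\e},0,z)$. Lemma \ref{reg} gives
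\begin{equation}\label{eval}
U_J[\sigma](X_z)-\sigma\log z^{1+\e}-U_J[\sigma]^\flat\in\S^{b+\e}.
\end{equation}
Let $P_m$ be the Legendre polynomial, and set
\[c_*=\frac12\sum_{i=1}^NP_m\Big(\cos\frac{2\pi i}N\Big),\qquad p=1+\frac{c_*}a .\]
The polynomial $P_m(\cos\theta)$ is a combination, with positive coefficients, of the functions $\cos(m-2k)\theta$, $0\le k\le m$. As $m$ is even, $c_*>0$ and $p>1$.

\begin{lem}\label{kernel}
Let $\sigma=z^\nu f(t)$, where $f$ is supported in $\{t\ge1\}$ and is bounded together with each derivative. If $J<\nu<J+1$, then $U_J[\sigma](X_z)=z^\nu Kf(t)$. If $J=\nu=m$ and $f=O(t^{-p})$, then
\[U_m[\sigma](X_z)-z^m\Big(Kf(t)+c_*\int_t^\infty f\Big)\in\S^{m+\e}.\]
In both cases $Kf(t)=\int k(t,\tau)f(t+\tau)\,d\tau$ where, for large $t$ and some $c>0$,
\[k=-\tfrac12(\tau^2+e^{-2\e t})^{-1/2}1_{|\tau|<1}+k_1,\qquad|\p_t^ik_1|\le C_ie^{-c|\tau|}.\]
\end{lem}

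\begin{proof}
Put $Y_t=(e^{-\e t},0,1)$ and substitute $z'=ze^{-\tau}$ in (\ref{pot}). By homogeneity, the kernel is
\[-\tfrac12e^{-(\nu+1)\tau}\sum_iG_J(Y_t,e^{-\tau}e_i).\]
For $|\tau|<1$ it has the stated singular part. As $\tau\to-\infty$ it is $O(e^{(J+1-\nu)\tau})$. As $\tau\to+\infty$ it equals
\[\tfrac12e^{-(\nu-J)\tau}\sum_i|Y_t|^JP_J(Y_t\cdot e_i/|Y_t|)+O(e^{-\tau}).\]
These expansions can be differentiated in $t$. When $\nu=J=m$, the last main term is $c_*+O(e^{-\e t})$, and we remove its restriction to $\tau>0$ from $k$.
\end{proof}

The singular part of $k$ has integral $-\e t+O(1)$, and its $t$-derivatives have bounded $L^1$ norms. Hence, for each $q\ge0$,
\begin{equation}\label{Kbound}
t^q|Kf(t)|\le(\e t+C_q)\sup t^q|f| ,
\end{equation}
and the iterated commutators of $K$ with $\p_t$ satisfy the same bound without the term $\e t$. We now fix $\e\in(0,1/2)$ so small that
\begin{equation}\label{eps}
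\frac{c_*}{p-1/2}+2\e<a .
\end{equation}
This is possible because $c_*=a(p-1)$.

Call $\rho$ a \emph{neck function} if $\rho=z^m(t^{-p}+f_1)$ for large $t$, with $\p_t^if_1=O(t^{-p-1/2})$ for all $i\ge0$. Then $z\rho'/\rho\to m$, and each $(z\p_z)^i\log\rho$, $i\ge1$, is bounded.

\begin{lem}\label{linmatch}
Let $\rho$ be a neck function, let $\nu>m$ not be an integer, and let $g(z)\in\S^b$ with $b>\nu$. There is $\sigma\in\S^\nu$ such that, with $J=\lfloor\nu\rfloor$,
\[\sigma\big(\log(2/\rho)-1\big)-U_J[\sigma]^\flat-g\in\S^{\nu+\e}.\]
\end{lem}

\begin{proof}
Write $\sigma=z^\nu f$ and $\Lambda=\log(2z^{1+\e}/\rho)-1=(a-\e)t+O(\log t)$. By (\ref{eval}) it suffices to solve, for some large $T$,
\[f=(1-\zeta(t-T))\,\Lambda^{-1}(Kf+z^{-\nu}g).\]
By (\ref{Kbound}), the right side is a contraction in $L^\infty$ with ratio at most $\e/(a-\e)+o(1)<1$. Differentiating $i$ times gives the same contraction acting on $\p_t^if$, plus terms controlled by lower derivatives. So each derivative of the Picard iterates is uniformly bounded, and $\sigma\in\S^\nu$.
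\end{proof}

\begin{pro}\label{match}
There are a neck function $\rho$ and a function $U\in\S^m$, harmonic off the half lines, such that
\[U-\rho\log(2s/\rho)\in\omega\S^m\quad\text{in }\C\cap\{s\ge\rho(z)\}.\]
\end{pro}

\begin{proof}
We first solve, for large $t$, the equation
\begin{equation}\label{nonlin}
f\big((a-\e)t+\log(2/f)\big)=Kf+c_*\int_t^\infty f .
\end{equation}
Let $f_0=(1-\zeta(t))t^{-p}$. For large $t$ we have $Kf_0=-\e tf_0+O(t^{-p})$ and $c_*\int_t^\infty f_0=atf_0$. So $f_0$ satisfies (\ref{nonlin}) up to an error $E$, which is $O(t^{-p}\log t)$ together with each derivative. With $n(f)=f\log(2/f)$, we look for $f=f_0+f_1$, where
\[f_1=\frac{1-\zeta(t-T)}{(a-\e)t}\Big(Kf_1+c_*\int_t^\infty f_1-n(f_0+f_1)+n(f_0)-E\Big).\]
On the ball $\sup t^{p+1/2}|f_1|\le1$ we have $n'(f_0+f_1)=O(\log t)$. As $T\to\infty$, the right side therefore has Lipschitz constant at most
\[\frac{\e+c_*/(p-1/2)+o(1)}{a-\e}<1,\]
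by (\ref{Kbound}) and (\ref{eps}), and its value at $f_1=0$ tends to $0$ in this norm. So there is a fixed point. Its derivatives are $O(t^{-p-1/2})$ by the argument of Lemma \ref{linmatch}.

Set $\rho=z^mf$ and $U=U_m[\rho]$. By (\ref{eval}), Lemma \ref{kernel} and (\ref{nonlin}), the mismatch
\[g=U^\flat-\rho\log(2/\rho)\]
belongs to $\S^{m+\e}$. Suppose more generally that $g\in\S^b$ with $b\ge m+\e$. Choose a non-integer $\nu\in(b-\e/4,b)$, take $\sigma$ from Lemma \ref{linmatch}, and replace $(\rho,U)$ by $(\rho+\sigma,U+U_J[\sigma])$. Then $\rho$ is still a neck function. Since $n'(\rho)=\log(2/\rho)-1$, the new mismatch lies in $\S^{\nu+\e}+\S^{2\nu-m}\subset\S^{b+\e/2}$.

After finitely many steps $g\in\S^{m+a}$. This class is contained in $\omega\S^m$ on $\{s\ge\rho\}$, and Lemma \ref{reg} finishes the proof.
\end{proof}

\section{Approximate solutions}

Fix $\rho$ and $U$ as in Proposition \ref{match}. Remove from a small punctured ball of $\R^3$ the $N$ horns $\{s<\rho(z)\}$. Let $\M$ be the double of what remains, glued along the boundaries of the horns. Over $\C$ we use on $\M$ the coordinates $(z,\xi,\theta)$, where
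\[x=\rho(z)\cosh\xi\,e^{i\theta}\]
and the two copies are $\xi\ge0$ and $\xi\le0$. The region $\{|\xi|\ge c\}$ is understood to include the points outside $\Gamma\C$. For small $r$, the level sets of $r$ in $\M$ are two spheres joined by $N$ necks, hence are diffeomorphic to $S$.

A function on $\M$ is \emph{symmetric} if it is invariant under $\Gamma$ and under the exchange of the two copies. Over $\C$ we now take $z\p_z$, $\p_\xi$, $\p_\theta$ as admissible fields; from here on, unless stated otherwise, $\p_z$ is taken at fixed $\xi$. On $\{|\xi|\ge1\}$ this gives the same classes $\S^b$ as before. On $\M$ we have $\xi,\lambda\in\S^0$, $1/d\in\S^{-m}$ and $\S^a\subset\omega\S^0$. Let $\mathcal D$ be the class of operators of order at most two in the admissible fields, with coefficients in $\S^0$.

Let $\eta=1-\zeta(|\xi|)$, and define
\[u=\begin{cases}\rho|\xi|+\eta\,\big(U-\rho\log(2s/\rho)\big)&\text{for }|\xi|\le3,\\[2pt]
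U+\chi\rho\,\big(|\xi|-\log(2s/\rho)\big)&\text{for }|\xi|\ge2.\end{cases}\]
The two formulas agree on the overlap when $r$ is small. Let $M_0$ be the immersion $(X,\pm u)$ of $\M$, with opposite signs on the two copies. Near $\xi=0$ it is $(X,\rho\xi)$, so it is smooth. Its unit normal is equivariant under all the symmetries. We have $u\in\S^m$ on each copy, and
\begin{equation}\label{close}
u-\rho|\xi|\in\omega\S^m\ \text{ over }\C,\qquad |\xi|-\log(2s/\rho)\in\lambda^2\S^0\ \text{ for }|\xi|\ge1 .
\end{equation}

\begin{lem}\label{geom}
For small $r$, the following hold on $M_0$, where $\L=d^2\J$.

$1^\circ$ Over $\C$, the matrix of the metric in the frame $(d^{-1}\p_\xi,d^{-1}\p_\theta,\p_z)$ is uniformly positive definite. It differs from the identity by an element of $\omega\S^0$, of size $O(\omega)+O(r^{2a/3})$. Also $d^2|A|^2-2\sech^2\xi\in\S^a$.

$2^\circ$ $\L-L\in\omega\mathcal D$ over $\C$, and $\L-d^2\Delta_{\R^3}\in\lambda\mathcal D$ on $\{|\xi|\ge2\}$.

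$3^\circ$ $d^2H\in\S^{m+a}$.
\end{lem}

\begin{proof}
By (\ref{close}), the images of the frame are, modulo $\S^a$,
\[(\tanh\xi\,e^{i\theta},0,\sech\xi),\qquad(ie^{i\theta},0,0),\qquad\big((\rho'/\rho)x,1,0\big).\]
Since $z\rho'/\rho$ is bounded, this gives the statement about the metric. For $|\xi|\le3$ we have $\omega\in\S^a$. So there $dA$ differs by $\S^a$ from the second fundamental form of the product of a catenoid with a line, scaled in the same way. This proves $3^\circ$ and the rest of $1^\circ$ in that region.

For $|\xi|\ge2$, $M_0$ consists of two graphs, and in the rest of this proof derivatives are Cartesian. Put $v=\rho|\xi|$. For each $z$, the function $v$ solves the minimal surface equation in $x$. By (\ref{close}),
\begin{equation}\label{jetclose}
(\nabla u,\ dD^2u)-(\nabla_xv,\ dD_x^2v)\in\S^a\quad\text{over }\C ,
\end{equation}
which completes $1^\circ$. The first half of $2^\circ$ follows from $1^\circ$, because $d\p_z=(d/z)z\p_z$ and $d/z\in\omega\S^0$. The second half holds because $\nabla u$ and $dD^2u$ lie in $\lambda\S^0$.

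Up to a factor in $\S^0$, $H$ equals $\Delta u-\mathcal N(u)$, where $\mathcal N(u)=u_iu_ku_{ik}/(1+|\nabla u|^2)$. Let $E=v-\rho\log(2s/\rho)\in\lambda^2\S^m$. Where $\chi=1$ we have $u=U+E$, and so
\[\Delta u=\Delta_xv+E_{zz}=\mathcal N_x(v)+E_{zz},\]
where $\mathcal N_x$ involves only $x$-derivatives. Here $d^2E_{zz}\in\omega^2\lambda^2\S^m=\S^{m+2a}$. As $\mathcal N$ is cubic, (\ref{jetclose}) gives
\[d^2\big(\mathcal N(u)-\mathcal N_x(v)\big)\in d\lambda^2\S^a\subset\S^{m+a}.\]
Where $\chi\ne1$ we have $\lambda\in\S^a$, and both $d^2\Delta u=d^2\Delta(\chi E)$ and $d^2\mathcal N(u)$ lie in $\S^{m+2a}$.
\end{proof}

The next lemma inverts $\L$ up to an error of higher order.

\begin{lem}\label{param}
Let $f\in\S^b$ be symmetric, and let $\nu\in(m,b)$ not be an integer. There is a symmetric $\phi\in\S^\nu$ with $\L\phi-f\in\S^{\nu+\e}$.
\end{lem}

\begin{proof}
Put $\phi_1=\chi L^{-1}(\chi f)$, with $z$ as a parameter. Since $|\xi|\lesssim|\log r|$ over $\C$, Lemma \ref{cat} gives $\phi_1\in\S^b$. By Lemma \ref{geom},
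\[f_1:=f-\L\phi_1\in\omega\S^b .\]
Apply Lemma \ref{reg} with $F=d^{-2}\eta f_1$, cut off away from $r=0$, and no line source. Call the result $W_1$. Apply Lemma \ref{linmatch} with $g=W_1^\flat$, and set $W=W_1+U_J[\sigma]$. Then $W\in\S^\nu$ and $d^2\Delta W=f_1$ for $|\xi|\ge2$. Over $\C$,
\[W-\sigma\big(\log(2s/\rho)-1\big)\in\S^{\nu+\e}+\omega\S^\nu .\]
Define
\[\phi_2=\eta W+\chi\sigma\Big(j(\xi)-\eta\big(\log(2s/\rho)-1\big)\Big)\in\S^\nu .\]

We estimate $\L\phi_2-f_1$ in two ways. Where $\chi=1$ we have $\phi_2-\sigma j\in\S^{\nu+\e}+\omega\S^\nu$. Since $Lj=0$, Lemma \ref{geom} gives
\[\L\phi_2-f_1\in\S^{\nu+\e}+\omega\S^\nu .\]
For $|\xi|\ge2$ we have $\phi_2-W\in\lambda\S^\nu$, and Lemma \ref{geom} gives
\[\L\phi_2-f_1\in\lambda\S^\nu .\]
Use the first bound where $\omega\le r^{a/2}$, and the second elsewhere, where $\lambda\le r^{a/2}$. As $\e<a/2$, the function $\phi=\phi_1+\phi_2$ is as required.
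\end{proof}

\begin{pro}\label{formal}
For every $b$ there is a symmetric $\phi\in\S^{m+3a/4}$ whose normal graph $M_1$ over $M_0$ has mean curvature in $\S^b$.
\end{pro}

\begin{proof}
Let $\mathcal H(\phi)=d^2H(\phi)$. The tensors $dA$ and $d^2\nabla A$ of $M_0$ are bounded, with components in $\S^0$. By (\ref{jets}), if $\phi\in\S^{m+3a/4}$ and $\phi'\in\S^\nu$ with $\nu\ge m+3a/4$, then
\[\mathcal H(\phi+\phi')-\mathcal H(\phi)-\L\phi'\in\S^{\nu+3a/4}.\]
We start from $\mathcal H(0)\in\S^{m+a}$. If $\mathcal H(\phi)\in\S^{b_1}$ with $b_1\ge m+a$, choose a non-integer $\nu\in(b_1-\e/2,b_1)$ and apply Lemma \ref{param} to $f=-\mathcal H(\phi)$. We get $\phi'$ with $\mathcal H(\phi+\phi')\in\S^{b_1+\e/2}$. After finitely many steps, $\mathcal H(\phi)\in\S^{b+2m}$.
\end{proof}

\section{A weighted estimate for the Jacobi operator}

Fix a hypersurface $M_1$ given by Proposition \ref{formal}, parametrized by $\M$. In this section $\nabla$, $A$, $\J$ and integrals refer to $M_1$. Its metric and its tensor $dA$ differ from those of $M_0$, in the frames above, by $\S^{3a/4}$.

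\begin{pro}\label{carl}
For each integer $\beta\ge m$ there are $r_1>0$ and $C$ such that
\[\|r^{\beta+m}\psi\|_{L^2}\le C\|r^\beta\J\psi\|_{L^2}\]
for all symmetric $\psi\in C_c^\infty(\{0<r<r_1\})$.
\end{pro}

Below, all functions are smooth, symmetric and compactly supported where $r$ is at most a fixed multiple of $r_1$. Constants may depend on $\beta$ and $M_1$, but not on $r_1$ once it is small. Set
\[\ell=1+|\log\omega|,\qquad h=\frac{\rho(r)}{d^2}+\frac1{d\ell},\qquad\|\psi\|_\gamma^2=\int r^{2\gamma}\big(|\nabla\psi|^2+h^2\psi^2\big).\]
Then $h\gtrsim1/r$ and $|A|\lesssim h$. Over $\C$ we also have $1/d\lesssim h\cosh\xi$ and $\omega\lesssim r^a\cosh\xi$. Let
\[B(\psi,\phi)=\int\nabla\psi\cdot\nabla\phi-|A|^2\psi\phi=-\int\phi\,\J\psi .\]
Over each cone we compare $B$ with
\[B_0(\psi,\phi)=\int Q(\psi,\phi)\,dz+\int\rho^2\cosh^2\xi\;\psi_z\phi_z\,d\xi\,d\theta\,dz .\]
By Lemma \ref{geom}, their integrands with respect to volume differ by at most a constant times
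\begin{equation}\label{compare}
(\omega+r^{2a/3})\big(|\nabla\psi||\nabla\phi|+h^2|\psi\phi|\big)+r^{2a/3}d^{-2}|\psi\phi| .
\end{equation}

Let $\tilde e(z,\xi)=e(\xi)\zeta(z^{a/2}\cosh\xi)$. It is supported where $\omega\lesssim r^{a/2}$. By Lemma \ref{cat}, $\tilde e-e$ and all its derivatives are $O(z^k\sech^k\xi)$ for every $k$. We call $\phi$ \emph{transverse} if
\[\int\phi\,\tilde e\cosh^2\xi\,d\xi\,d\theta=0\quad\text{for every }z .\]
Each $\psi$ decomposes uniquely as $\psi=c(z)\tilde e+\psi^\perp$, with $\psi^\perp$ transverse. Put
\[|c|_\gamma^2=\int z^{2\gamma}(c^2+\rho^2c'^2)\,dz ,\]
so that $\|c\tilde e\|_\gamma\lesssim|c|_\gamma$.

\begin{lem}\label{coupling}
If $\phi$ is transverse, then $|B(c\tilde e,\phi)|\lesssim|c|_{\gamma+2a/3}\|\phi\|_{-\gamma}$ for each fixed $\gamma$.
\end{lem}

\begin{proof}
If $\tilde e$ were $e$, both terms of $B_0(c\tilde e,\phi)$ would vanish, by the eigenvalue equation and by transversality and its $z$-derivative. So $B_0(c\tilde e,\phi)$ contains only terms carrying an arbitrarily high power of $z$. The error (\ref{compare}) is at most
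\[Cr^{2a/3}\cosh^2\xi\,\big(|\nabla(c\tilde e)|+h|c\tilde e|\big)\big(|\nabla\phi|+h|\phi|\big),\]
and the decay of $e$ absorbs the power of $\cosh\xi$.
\end{proof}

\begin{lem}\label{transverse}
Let $\beta$ be an integer. If $r_1$ is small and $\psi$ is transverse, then
\[\|\psi\|_\beta\lesssim\Theta:=\sup\{B(\psi,\phi):\phi\text{ transverse},\ \|\phi\|_{-\beta}\le1\}.\]
\end{lem}

\begin{proof}
Let $k$ be large and let $\vartheta_k=1-\zeta(k^{-1}\log\ell)$. Then $\vartheta_k=0$ for $\ell\le e^k$, $\vartheta_k=1$ for $\ell\ge e^{2k}$, and $|\nabla\vartheta_k|\lesssim h/k$. We choose $k$ first and $r_1$ afterwards, and implicit constants do not depend on $k$. For small $r_1$ we have $\vartheta_k=1$ on $\spt\tilde e$. So multiplication by $\vartheta_k$ preserves transversality, and $(1-\vartheta_k)\phi$ is always transverse. Moreover
\begin{equation}\label{comm}
|B(\vartheta_k\psi,\phi)-B(\psi,\vartheta_k\phi)|=\Big|\int\nabla\vartheta_k\cdot(\psi\nabla\phi-\phi\nabla\psi)\Big|\lesssim k^{-1}\|\psi\|_\beta\|\phi\|_{-\beta}.
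\end{equation}
Put $\psi_1=\vartheta_k\psi$ and $\psi_2=\psi-\psi_1$.

\emph{The inner part.} The function $v=z^\beta\psi_1$ is transverse. On a slice, let $|\xi|=\Xi$ be the boundary of $\C$. Then $\ell$ is comparable to $1+\Xi-|\xi|$, and $v$ vanishes at $|\xi|=\Xi$. Hardy's inequality gives $\int v^2\ell^{-2}d\xi\lesssim\int v_\xi^2\,d\xi$. With Lemma \ref{cat}, this yields $B_0(v,v)\gtrsim\|v\|_0^2$.

On $\spt v$, the quantities $\omega\ell$ and $r^{2a/3}\ell^2$ are as small as we wish. So (\ref{compare}) gives $B(v,v)\gtrsim\|v\|_0^2$. Since $1/z\lesssim\omega\ell h$, we get
\[B(\psi_1,z^{2\beta}\psi_1)=B(v,v)-\beta^2\int z^{-2}|\nabla z|^2v^2\gtrsim\|\psi_1\|_\beta^2 .\]
By (\ref{comm}), $\|\psi_1\|_\beta\lesssim\Theta+k^{-1}\|\psi\|_\beta$.

\emph{The outer part.} For $f\in C_c^\infty(\R^3\setminus\{0\})$, let
\[[f]_\gamma^2=\int_{\R^3}r^{2\gamma}(|\nabla f|^2+r^{-2}f^2).\]
The logarithmic Hardy inequality in the discs $z=\text{const}$ gives
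\begin{equation}\label{hardy}
\int_{\R^3}r^{2\gamma}(d\ell)^{-2}f^2\lesssim[f]_\gamma^2 .
\end{equation}
For small $r_1$, on $\{\ell\le e^{4k}\}$ the metric is as close as we wish to the flat one, and $r|A|$ and $r\rho/d^2$ are as small as we wish. So $\|\cdot\|_\gamma$ and $[\,\cdot\,]_\gamma$ are comparable for functions supported there.

Regard $\psi_2$ as a function on $\R^3$. Write $\psi_2=r^{-\beta-1/2}\hat\psi$, and write test functions as $\phi=r^{\beta-1/2}\hat\phi$. Use the variables $(\log r,X/r)\in\R\times S^2$. The norms $[\psi_2]_\beta$ and $[\phi]_{-\beta}$ become comparable to $H^1$ norms. The pairing $\int\nabla\psi_2\cdot\nabla\phi$ becomes the multiplier
\[(n+\tfrac12)^2-(i\kappa-\beta)^2 ,\]
where $\kappa$ is the Fourier variable and $n$ the degree of the spherical harmonic. As $\beta$ is an integer, its modulus is $\gtrsim1+\kappa^2+n^2$. Hence there is $\phi\in C_c^\infty(\R^3\setminus\{0\})$, which we can average over $\Gamma$, with
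\[[\phi]_{-\beta}\le1,\qquad\int_{\R^3}\nabla\psi_2\cdot\nabla\phi\gtrsim[\psi_2]_\beta .\]
Multiply $\phi$ by $1-\vartheta_{2k}$ and by a radial cutoff at a scale comparable to $r_1$, equal to $1$ on $\spt\psi_2$. The pairing is unchanged, and by (\ref{hardy}) the norm stays bounded. Then $B(\psi_2,\phi)\gtrsim\|\psi_2\|_\beta$, and (\ref{comm}) gives $\|\psi_2\|_\beta\lesssim\Theta+k^{-1}\|\psi\|_\beta$.

Add the two estimates and take $k$ large.
\end{proof}

In the direction $\tilde e$, the form $B$ is that of a rapidly oscillating ordinary differential equation. We estimate it by a multiplier.

\begin{lem}\label{wave}
Let $\gamma\ge m$ and $\tilde c=z^{2\gamma+1}c'$. If $r_1$ is small, then $B(c\tilde e,\tilde c\tilde e)\gtrsim|c|_\gamma^2$.
\end{lem}

\begin{proof}
Integrating over the slices, we obtain the exact identity
\[B(c\tilde e,\tilde c\tilde e)=\int\big(b_2c'\tilde c'+b_1(c\tilde c)'-b_0c\tilde c\big)\,dz .\]
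Here $b_2$, $b_1$, $b_0$ are the slice integrals of $\tilde e^2|\nabla z|^2$, of $\tilde e\nabla\tilde e\cdot\nabla z$ and of $|A|^2\tilde e^2-|\nabla\tilde e|^2$. Let $I=N\int e^2\cosh^2\xi\,d\xi\,d\theta$. By Lemma \ref{geom} and the decay of $e$,
\[\rho^{-2}b_2-I,\qquad\rho^{-1}b_1,\qquad b_0-\mu I\]
all belong to $\S^{2a/3}$. Put $b=b_0+b_1'$. Then $b\to\mu I$, $zb'\to0$ and $zb_2'/b_2\to2m$. Integration by parts gives
\[B(c\tilde e,\tilde c\tilde e)=\frac12\int z^{2\gamma}\Big[\big((2\gamma+1)b_2-zb_2'\big)c'^2+\big((2\gamma+1)b+zb'\big)c^2\Big]dz .\]
Since $2\gamma+1>2m$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carl}]
Write $\psi=c\tilde e+\psi^\perp$. Set $\gamma=\beta+a/2$ and $F=\|r^{\beta+1}\J\psi\|_{L^2}$. As $h\gtrsim1/r$, we have $|B(\psi,\phi)|\lesssim F\|\phi\|_{-\beta}$. Lemmas \ref{transverse} and \ref{coupling} give
\begin{equation}\label{one}
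\|\psi^\perp\|_\beta\lesssim F+|c|_{\beta+2a/3}\lesssim F+r_1^{a/6}|c|_\gamma .
\end{equation}
In particular $\|\psi\|_\gamma\lesssim F+|c|_\gamma$.

Next we control $c''$. The function $c$ is a slice average of $\psi$, with a weight that decays faster than any power of $\sech\xi$. Apply the interior $H^2$ estimate for $\J$ on balls of radius comparable to $d$, and sum with this weight. We obtain
\begin{align*}
\int z^{2\gamma}\rho^4c''^2\,dz&\lesssim\int_{\C}r^{2\gamma}\sech^2\xi\,\big(|\nabla\psi|^2+d^{-2}\psi^2+d^2|\J\psi|^2\big)\\
&\lesssim\|\psi\|_\gamma^2+F^2 .
\end{align*}
Let $\tilde c=z^{2\gamma+1}c'$. Since $z^{1+7a/6}\lesssim\rho$, it follows that
\[|\tilde c|_{-\gamma+7a/6}\lesssim F+|c|_\gamma .\]
We also have $\|r^{-\gamma-1}\tilde c\tilde e\|_{L^2}\lesssim|c|_\gamma$. Note that $-\gamma+7a/6=-\beta+2a/3$. By Lemmas \ref{wave} and \ref{coupling},
\[|c|_\gamma^2\lesssim|B(\psi,\tilde c\tilde e)|+|B(\psi^\perp,\tilde c\tilde e)|\lesssim F|c|_\gamma+\|\psi^\perp\|_\beta\big(F+|c|_\gamma\big).\]
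Insert (\ref{one}) and take $r_1$ small. We get $|c|_\gamma\lesssim F$. Hence
\[\|r^{\gamma-1}\psi\|_{L^2}\lesssim\|\psi\|_\gamma\lesssim F ,\]
which is stronger than the stated estimate.
\end{proof}

\section{Minimal hypersurfaces with necks at a flat singular point}

We can now correct the approximate solution.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta=8m+8$. By Proposition \ref{formal}, choose $M_1$ with mean curvature $H_1\in\S^{\beta+m+2}$. Let $r_1$ be given by Proposition \ref{carl}.

\emph{A right inverse.} Let $f$ be symmetric with $r^{-\beta-m}f\in L^2$. By Proposition \ref{carl}, the functional $r^\beta\J\psi\mapsto\int f\psi$ is well defined and bounded in $L^2$. The Riesz theorem, in the closure of its domain, gives a symmetric function $Gf$, linear in $f$, such that
\[\J Gf=f\ \text{ in }\{r<r_1\},\qquad\|r^{-\beta}Gf\|_{L^2}\lesssim\|r^{-\beta-m}f\|_{L^2}.\]
The equation holds against all test functions, since these can be averaged over the symmetries.

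Let $\delta=r^{m+1}$, which is much smaller than $d$. The intrinsic balls of radius $2\delta$ have uniformly bounded geometry after rescaling by $\delta^{-1}$. Let $|\phi|_k$ be the $C^{k,1/2}$ norm on the rescaled ball of radius $\delta$ about a point, and let
\[|||\phi|||_{k,\nu}=\sup_{r\le r_1/2}r^{-\nu}|\phi|_k .\]
The area of $M_1$ is finite. Passing from $L^2$ bounds to pointwise bounds by interior Schauder estimates costs the factor $\delta^{-3/2}$. So, for $f$ supported in $\{r\le r_1/4\}$,
\begin{equation}\label{G}
|||Gf|||_{2,6m+6}\lesssim|||f|||_{0,\beta+m}.
\end{equation}

\emph{The fixed point.} Write the mean curvature of a normal graph over $M_1$ as $H_1+\J\phi+\mathcal Q(\phi)$. By (\ref{jets}), on the unit ball of $|||\cdot|||_{2,6m+6}$ we have
\[|\mathcal Q(\phi)-\mathcal Q(\phi')|_0\lesssim\delta^{-3}(|\phi|_2+|\phi'|_2)|\phi-\phi'|_2\lesssim r^{\beta+m+1}|||\phi-\phi'|||_{2,6m+6}.\]
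Also $|H_1|_0\lesssim r^{\beta+m+1}$. By (\ref{G}), for $r_0$ small the map
\[\phi\longmapsto-G\big(\zeta(r/r_0)(H_1+\mathcal Q(\phi))\big)\]
is a contraction of the symmetric part of this ball. The graph $M$ of its fixed point is minimal for $r<r_0$, and is therefore smooth there.

\emph{Properties of $M$.} The immersion $M$ differs from $M_0$ by $O(r^{m+a/2})=o(\rho)$, in $C^2$ at scale $\rho$. By (\ref{close}), the dilations of $M_0$ in $3^\circ$ converge to the product of a catenoid with a line. The same then holds for $M$, smoothly by elliptic regularity. Over $\C$, the points of $M_0$ satisfy $s\ge\rho(z)$, so those of $M$ satisfy $s\ge\rho(z)/2$. This proves $2^\circ$ and $3^\circ$. The height bound in $1^\circ$ follows from $u\in\S^m$.

On $M$, the distance to the origin is $r(1+o(1))$ and its gradient is asymptotic to that of $r$, which has length close to $1$. So, for small $R$, the part of $M$ in $B(0,R)\setminus\{0\}$ is a proper immersion of $S\times(0,1)$.

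For each $\tau>0$, the dilations of $M$ converge in $C^1$ to two copies of $P$ over $\{\omega\ge\tau\}$. Over $\C$ the volume element is comparable to $\rho^2\cosh^2\xi\,d\xi\,d\theta\,dz$. Hence the part of $M$ where $\omega\le\tau$ and $r\le R'$ has area at most $(C\tau^2+o(1))R'^3$ as $R'\to0$. Therefore the dilations of $V=V_M$ converge to $2V_P$.

Finally, $V$ is stationary away from $0$ and has mass $O(R'^3)$ in $B(0,R')$. Cutting off a test field in this ball changes its first variation by $O(R'^2)$. So $V$ is stationary in $B(0,R)$.
\end{proof}

\section{Generalization to higher dimensions}

Products give the failure of graphical regularity at multiplicity two in every higher dimension.

\begin{thm}
Let $n\ge3$, $k\ge1$ and $\tau>0$, and let $\Pi$ be a hyperplane through $0$ in $\R^{n+1}$. There is a stationary integral $n$-varifold $V$ in $B(0,1)$ with the following properties.

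$1^\circ$ The only tangent varifold of $V$ at $0$ is $2V_\Pi$, and the mass of $V$ is at most $(2+\tau)\mathcal H^n(\Pi\cap B(0,1))$.

$2^\circ$ $\operatorname{dist}(y,\Pi)\le\tau|y|^k$ for all $y\in\spt V$.

$3^\circ$ The orthogonal projection of $\spt V$ onto $\Pi$ contains no neighbourhood of $0$.
\end{thm}

\begin{proof}
Take $M$ from Theorem \ref{main}, with $m>k+1$. The product $M\times\R^{n-3}$ induces a stationary integral varifold near $0$. Its only tangent at $0$ is twice $P\times\R^{n-3}$, which we rotate to $\Pi$. After a sufficiently large dilation, $1^\circ$ follows from the convergence to this tangent, and $2^\circ$ from the height bound. Property $3^\circ$ is unaffected by dilations.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.
\bibitem{AA} W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, Invent. Math. 34 (1976), 83--97.
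\bibitem{BMW} S. Becker-Kahn, P. Minter and N. Wickramasekera, On the nature of stationary integral varifolds near multiplicity 2 planes, preprint, 2025.
\bibitem{DHLS} C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, Stationary varifolds with singularities II, arXiv:2609.20647.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.
\bibitem{Ka} N. Kapouleas, Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I, J. Differential Geom. 106 (2017), 393--449.
\bibitem{KR} J. B. Keller and S. I. Rubinow, Slender-body theory for slow viscous flow, J. Fluid Mech. 75 (1976), 705--714.
\bibitem{Ko} J. Kol\'a\v r, Non-unique conical and non-conical tangents to rectifiable stationary varifolds in $\R^4$, arXiv:1303.3677.
\bibitem{KMW} B. Krummel, P. Minter and N. Wickramasekera, A branch set stratification for stationary varifolds with epsilon-regularity, arXiv:2606.01511.
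\bibitem{Li} X. Liang, Unique tangent behavior for 1-dimensional stationary varifolds, arXiv:1808.10079.
\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, Geom. Funct. Anal. 16 (2006), 924--958.
\bibitem{MM} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, Comm. Pure Appl. Math. 55 (2002), 1507--1568.
\bibitem{MW} P. Minter and N. Wickramasekera, A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$, J. Amer. Math. Soc. 37 (2024).
\bibitem{OA} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 2026, github.com/openai/math.
\bibitem{Si} L. Simon, Lectures on Geometric Measure Theory, Australian National University, 1983.
\bibitem{Si23} L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$, Ann. of Math. 197 (2023).
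\bibitem{SW} L. Simon and N. Wickramasekera, Stable branched minimal immersions with prescribed boundary, J. Differential Geom. 75 (2007), 143--173.
\bibitem{Sz} G. Sz\'ekelyhidi, Minimal hypersurfaces with cylindrical tangent cones, preprint, 2021.
\end{thebibliography}

\end{document}
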